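\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\HH}{\mathbf{H}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Curr}{\operatorname{Curr}}
\newcommand{\DF}{\operatorname{DF}}
\newcommand{\ent}{\operatorname{ent}}

\title{Few closed geodesics can be pinched}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Sigma$ be a hyperbolic surface of finite area and let $X$ be a rank one
symmetric space. A closed geodesic on $\Sigma$ can be \emph{pinched} in $X$ if it is
parabolic in some discrete faithful representation $\pi_1(\Sigma)\to\Isom(X)$ which
keeps the cusps parabolic. We prove that, of the exponentially many closed geodesics
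of word length at most $L$, at most $\exp(CL^{1-\epsilon})$ can be pinched in $X$.
The same bound holds for the circle quotients which occur as limit sets. This gives,
in rank one, a general restriction theorem of the kind proposed by Schwartz. We also
prove that translation length extends to a jointly continuous function of a discrete
faithful representation and a geodesic current, for every torsion-free hyperbolic
group and every $X$. For measured laminations and hyperbolic $3$--space this is a
theorem of Brock.
\end{abstract}

\section{Introduction}

Which closed geodesics on a hyperbolic surface can be shrunk to length zero while the
surface group stays discrete? For representations into $PSL_2(\mathbf C)$ the answer
is classical: only the simple ones. The reason comes from $3$--manifold topology and
does not survive in higher dimensions. In $\HH^4$, and in the complex hyperbolic
plane, some curves which cross themselves can be pinched as well. In the
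geometrically finite case the limit set is then a circle glued to itself along a
family of crossing chords.

Schwartz \cite{S} called these spaces \emph{circle quotients} and built piecewise
linear models for the ones which come from cusped surfaces. He expected that a given
Lie group could realize only rather special circle quotients, and he proposed a
general restriction theorem as a way to control degenerations of surface groups. We
prove such a theorem for all the rank one Lie groups, and for closed surfaces as well
as cusped ones.

\subsection{Statement of results}

Let $X$ be a rank one symmetric space of noncompact type, scaled so that its largest
sectional curvature is $-1$. Let $h$ be the exponential growth rate of the volume of
balls in $X$. For real hyperbolic $n$--space $h=n-1$, and for complex hyperbolic
$n$--space $h=2n$.

Each group $G$ below comes with a finite generating set, and $|g|$ is the word length
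of $g$. The word length of a conjugacy class is the least word length of a member.
Given $\rho\colon G\to\Isom(X)$, let
\[
\ell_\rho(w)=\lim_{k\to\infty}\frac1k\, d(x,\rho(w)^kx)
\]
be the translation length of $\rho(w)$. It vanishes when $\rho(w)$ is parabolic.

Let $\Sigma=\HH^2/G$ be an orientable hyperbolic surface of finite area. We call
$\rho$ \emph{admissible} if it is discrete and faithful and takes the parabolic
elements of $G$, if there are any, to parabolic elements. We do not assume geometric
finiteness.

\begin{theorem}\label{count}
There are constants $\epsilon=\epsilon(X)>0$ and $C$ with the following property. For
$L\ge1$ and $T\ge 0$, the number of conjugacy classes $w$ in $G$ such that $|w|\le L$
and $\ell_\rho(w)\le T$ for some admissible $\rho$ is at most
\[
\exp\big(hT+CL^{1-\epsilon}\big).
\]
In particular, at most $\exp(CL^{1-\epsilon})$ classes of word length at most $L$ can
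be pinched in $X$.
\end{theorem}

The representation is allowed to depend on $w$, and it ranges over a noncompact space.
When $\Sigma$ is closed it has about $e^L/L$ closed geodesics of length at most $L$.
So the coefficient $h$ is sharp for $X=\HH^2$. It also follows that, for any $K>h$,
only an exponentially small proportion of the closed geodesics can be shortened by a
factor of $K$ in a discrete faithful representation.

Now let $G$ be any lattice in $PSL_2(\R)$, possibly with torsion. A \emph{pattern}
$\Gamma$ is the set of all lifts to $\HH^2$ of finitely many closed geodesics of
$\HH^2/G$. Its \emph{size} is the sum of the word lengths of the corresponding
primitive conjugacy classes. The circle quotient $Q_\Gamma$ is obtained from
$\partial\HH^2$ by identifying the two ends of each geodesic in $\Gamma$. The case
$G=PSL_2(\Z)$ gives the modular circle quotients of \cite{S}. We say that $\Gamma$ is
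\emph{realized} in $X$ if $Q_\Gamma$ is equivariantly homeomorphic to the limit set of
a discrete faithful representation $G\to\Isom(X)$.

\begin{theorem}\label{quotients}
There are constants $\epsilon=\epsilon(X)>0$ and $C$ such that, for all $L\geq 1$, at
most $\exp(CL^{1-\epsilon})$ patterns of size at most $L$ are realized in $X$.
\end{theorem}

Our method also controls limits of representations, and here surfaces play no special
role. Let $G$ be a non-elementary torsion-free hyperbolic group. Let $\DF(G,X)$ be the
space of discrete faithful representations $G\to\Isom(X)$, with the topology of
convergence on generators. Let $\Curr(G)$ be the space of \emph{geodesic currents},
that is, of $G$--invariant Radon measures on the space of unordered pairs of distinct
points of $\partial G$, with the weak-$*$ topology. Each nontrivial conjugacy class
defines a current, and the positive multiples of these are dense \cite{Bon}.

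\begin{theorem}\label{continuity}
The function $(\rho,w)\mapsto\ell_\rho(w)$ has a unique continuous extension
\[
\DF(G,X)\times\Curr(G)\to[0,\infty)
\]
which is homogeneous of degree one in the current.
\end{theorem}

On a closed surface, a probability measure $\mu$ invariant under the geodesic flow
determines a current. Let $\ent(\mu)$ denote the entropy of $\mu$.

\begin{corollary}\label{entropy}
Let $\Sigma$ be closed. Then $\ent(\mu)\le h\,\ell_\rho(\mu)$ for all
$\rho\in\DF(\pi_1\Sigma,X)$ and all $\mu$. In particular, if $\rho_k\to\rho$ in
$\DF(\pi_1\Sigma,X)$ and $\rho_k$ pinches $w_k$, then every weak limit of the
probability measures carried by the geodesics $w_k$ has zero entropy.
\end{corollary}

Finally, the count in Theorem \ref{count} holds for bounded families of
representations of other groups. Fix a point $o\in X$. We call $\rho$
\emph{$D$--bounded} if each generator moves $o$ by at most $D$.

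\begin{theorem}\label{bounded}
Let $G$ be a non-elementary torsion-free hyperbolic group and let $D\geq 1$. The
conclusion of Theorem \ref{count} holds when $\rho$ ranges over the $D$--bounded
members of $\DF(G,X)$, with $C$ depending also on $D$.
\end{theorem}

If $G$ does not split over a trivial or cyclic subgroup then, for some $D$, every
member of $\DF(G,X)$ is conjugate to a $D$--bounded one. This is the compactness
theorem which comes from the work of Bestvina, Paulin and Rips; see
\cite[Chapters 10 and 12]{Ka}. For such groups Theorem \ref{bounded} covers all
discrete faithful representations.

\subsection{Comparisons and questions}

\begin{enumerate}
\item In $PSL_2(\mathbf C)$ the pinched curves are simple, and Birman and Series
\cite{BS} showed that simple closed geodesics grow polynomially. Minsky and Wang
\cite{MW} pinch a non-simple curve on each closed surface in $\HH^4$, building on work
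of Lee. Remfort-Aurat \cite{RA} does so in the complex hyperbolic plane. In the other
direction, the Margulis lemma prevents a \emph{single} representation from pinching
all the words in a large ball; see \cite{BF}. Beyond dimension $3$ we know of no
earlier bound on the set of curves which can be pinched, not even that it has density
zero.

\item Thurston asserted, and Brock \cite{Br} proved, that length extends continuously
to pairs consisting of a Kleinian surface group and a measured lamination. For one
proper \emph{cocompact} action of a hyperbolic group, the extension to currents is due
to Bonahon \cite{Bon} and Erlandsson--Parlier--Souto \cite{EPS}. We use their result
to prove Theorem \ref{continuity}. Kapovich and Lustig \cite{KL} proved joint
continuity for very small actions of free groups on $\R$--trees.

\item Minsky and Wang \cite{MW} study several kinds of \emph{ending currents}, which
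replace ending laminations in higher dimensions. Their sharper results assume a
Cannon--Thurston map, which need not exist for a surface group in $\HH^n$ \cite{Du}.
Theorem \ref{continuity} identifies their contracting ending currents with the zeros
of $\ell_\rho$, without that assumption. These currents can cross themselves, but by
Corollary \ref{entropy} they have zero entropy, as measured laminations do.
\end{enumerate}

The condition on the cusps in Theorem \ref{count} is necessary. In the free group
$\langle a,b,c\rangle$, each of the exponentially many elements $cu$ with
$u\in\langle a,b\rangle$ belongs to a basis, and so is parabolic in some discrete
faithful action on $\HH^2$.

We leave two questions open. We do not know whether the number of curves which can be
pinched in $X$ is actually polynomial in $L$. We also have no restriction theorem in
higher rank, since our argument depends on negative curvature.

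\subsection{Some ideas in the proof}

Follow a geodesic word in $G$ and watch the corresponding orbit points in $X$. Suppose
they travel out along a segment and then return along it. A path which stays far from
the segment makes very slow progress along it. So, if the excursion is long compared
with the word, the outward and return trips must pass close to each other many times.
Each close pass gives a subword which moves the base point only a little. These
subwords are nested, so they have different lengths and are different group elements.
Discreteness limits their number. Balancing the two effects gives
\[
d(o,\rho(uv)o)\ \ge\ d(o,\rho(u)o)+d(o,\rho(v)o)-C|uv|^{1-\theta},
\qquad \theta=\frac1{2h+1},
\]
whenever $|uv|=|u|+|v|$ and $\rho$ is $D$--bounded. This is a weak relative of the
bounded cancellation lemma \cite{Co}. The error is small enough to be summed over
dyadic scales, as in the familiar treatment of nearly additive sequences.

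It follows that a pinched word of length $L$ is a product of blocks of length
$\sqrt L$ which, on average, move the base point by much less than $\sqrt L$. For one
representation there are few such blocks. Warren's bound on sign patterns of
polynomials \cite{Wa} shows that the list of such blocks takes few values as the
representation varies.

For surfaces we must also deal with unbounded representations. We replace the Cayley
graph by a pleated surface, whose thick part supplies good base points. We then prove
a weak form, valid in every $X$, of Thurston's theorem on the efficiency of pleated
surfaces \cite{Th}. It says that a pinched curve has length $O(L)$ on the pleated
surface.

\subsection{Overview of the paper}

Section 2 proves the Backtracking Lemma and two counting estimates. Section 3 treats
pleated surfaces. Section 4 proves Theorem \ref{count}, and Section 5 proves the other
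results. The proofs of Theorems \ref{continuity} and \ref{bounded} use nothing from
Sections 3 and 4.

The letter $\kappa$ denotes positive constants which depend only on $X$. The letter
$C$ denotes positive constants which may also depend on $\Sigma$, on $G$ and its
generators, and on $D$ when it is present. Both may change from line to line. Neither
depends on $\rho$, $w$, $L$ or $T$.

\section{Backtracking}

\subsection{The Backtracking Lemma}

Let $x$ be a $1$--Lipschitz map from an interval of $\R$ into $X$. We abbreviate
$d(x(s),x(u))$ to $d(s,u)$. Fix $A,\nu\ge1$. We call $t$ a \emph{cut time}, with
constants $(A,\nu)$, if for every $R\ge1$ the set
\begin{equation}\label{cut}
\{\,u-s \mid s\le t\le u,\ \ d(s,u)\le R\,\}
\end{equation}
can be covered by at most $Ae^{\nu R}$ intervals of length $1$.

\begin{lemma}[Backtracking Lemma]\label{back}
Let $\theta=1/(2\nu+1)$. There is a constant $B=B(A,\nu)$ such that, for any cut times
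$t_0<\dots<t_N$,
\[
\sum_{i=1}^N d(t_{i-1},t_i)\ \le\ d(t_0,t_N)+BN^\theta(t_N-t_0)^{1-\theta}.
\]
\end{lemma}

\begin{proof}
We begin with three cut times $s<t<u$. Put $\ell=u-s$ and
\[
2P=d(s,t)+d(t,u)-d(s,u).
\]
We claim that $2P\le B_0\ell^{1-\theta}$, where $B_0=B_0(A,\nu)$. Since $2P\le\ell$,
we may assume that $\ell\ge1$.

Let $I$ be the geodesic segment from $x(t)$ to $x(u)$. Let $\phi(v)$ be the distance
from $x(t)$ to the point of $I$ nearest to $x(v)$. The function $\phi$ is
$1$--Lipschitz, with $\phi(t)=0$ and $\phi(u)\ge P$. Let $z$ be the point of $I$
nearest to $x(s)$. Comparison with a hyperbolic right triangle gives
$d(s,u)\ge d(x(s),z)+d(z,x(u))-2$, and hence $\phi(s)\ge P-1$.

For each integer $j$ with $1\le j\le P-1$ we define an interval $U_j\subset[t,u]$. It
ends at the first time after $t$ when $\phi=j$, and it begins at the last earlier time
when $\phi=j-1$. Running time backwards from $t$, we define $S_j\subset[s,t]$ in the
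same way. These intervals have disjoint interiors and length at least $1$, and they
move away from $t$ as $j$ increases. On $S_j\cup U_j$ we have $j-1\le\phi\le j$.

Let $R\ge0$. Outside the $R$--neighborhood of $I$, projection to $I$ shrinks lengths
by a factor of at least $\cosh R$. So any of our intervals on which $x$ avoids this
neighborhood has length at least $\cosh R$. Hence, for all but at most $\ell/\cosh R$
values of $j$, there are times $s_j\in S_j$ and $u_j\in U_j$ at which $x$ is within
$R$ of $I$. For these $j$,
\[
d(s_j,u_j)\le 2R+1.
\]
If $j'\ge j+2$ then $u_{j'}-s_{j'}\ge u_j-s_j+2$. Thus an interval of length $1$
contains $u_j-s_j$ for at most two values of $j$. Since $t$ is a cut time,
\[
P-2\ \le\ 2\ell e^{-R}+2Ae^{\nu(2R+1)}.
\]
We take $e^R=\ell^\theta$. Since $2\nu\theta=1-\theta$, this proves the claim.

For general $N$, merge the intervals $[t_{i-1},t_i]$ in adjacent pairs, possibly
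leaving one over, and repeat until a single interval remains. Number the rounds
$k=0,1,2,\dots$. In round $k$ there are at most $N/2^k$ merges, and the merged
intervals have disjoint interiors. By the claim and H\"older's inequality, round $k$
lowers the sum of the distances by at most $B_0(N/2^k)^\theta(t_N-t_0)^{1-\theta}$.
Summing over $k$ proves the lemma.
\end{proof}

\begin{corollary}\label{periodic}
Suppose that $x(t+\ell)=\rho(w)x(t)$ for all $t\in\R$, and that
$t_0<\dots<t_N=t_0+\ell$ are cut times. Then
\[
\sum_{i=1}^N d(t_{i-1},t_i)\ \le\ \ell_\rho(w)+BN^\theta\ell^{1-\theta}.
\]
\end{corollary}

\begin{proof}
The set of cut times is invariant under translation by $\ell$. Apply the lemma to $k$
periods, divide by $k$, and let $k\to\infty$.
\end{proof}

\subsection{Growth of orbits}

We regard $\Isom(X)$ as a group of matrices by means of the adjoint representation. We
use a basis which is orthonormal for the inner product defined by the Cartan
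involution at $o$. Let $q(g)$ be the sum of the squares of the entries of $g$. By the
Cartan decomposition, $q(g)$ is a strictly increasing function of $d(o,go)$, and
$q(g)\le\kappa e^{\kappa d(o,go)}$.

Let $G$ be a torsion-free hyperbolic group, for example a free group or a closed
surface group. Virtually nilpotent subgroups of $G$ are cyclic, and the centralizer of
a nontrivial element is cyclic and malnormal. In a discrete subgroup of $\Isom(X)$ the
stabilizer of a point of $\partial X$ is virtually nilpotent. So, under a discrete
faithful representation, non-commuting elements of $G$ have no common fixed point in
$\partial X$.

The next lemma is a standard consequence of the Zassenhaus lemma.

\begin{lemma}\label{growth}
Let $\rho\in\DF(G,X)$. Suppose that two non-commuting elements $a,b\in G$ each move
$y\in X$ by at most $R$. Then any ball of radius $s$ contains $\rho(g)y$ for at most
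$\kappa e^{\kappa R+hs}$ elements $g\in G$.
\end{lemma}

\begin{proof}
We may take $y=o$. By the Zassenhaus lemma there is a $\delta=\delta(X)>0$ such that,
in any discrete subgroup, the elements within $\delta$ of the identity matrix generate
a nilpotent group. Suppose that $g\ne1$ and that $\rho(g)$ is within
$\kappa^{-1}e^{-\kappa R}$ of the identity, with $\kappa$ large. Then $g$, $aga^{-1}$
and $bgb^{-1}$ generate a nilpotent, hence cyclic, group. By malnormality $a$ and $b$
both lie in the cyclic centralizer of $g$, a contradiction.

Therefore the matrices $\rho(g)$ which move $o$ by at most $2$ form a
$\kappa^{-1}e^{-\kappa R}$--separated subset of a fixed compact set. There are at most
$\kappa e^{\kappa R}$ of them. This proves the lemma for unit balls. A ball of radius
$s$ can be covered by $\kappa e^{hs}$ unit balls.
\end{proof}

\subsection{Counting over all representations}

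Fix $M\ge1$. Given $L\ge2$, let $\mathcal D\subset G$ consist of the elements of word
length at most $M\sqrt L$, together with the elements $uc^kv$ with $|u|,|c|,|v|\le M$
and $|k|\le ML$. Let $0\le T\le ML$. We call $g\in G$ \emph{$T$--cheap} if there are a
representation $\rho\colon G\to\Isom(X)$ and points $y_1,\dots,y_b\in X$, with
$b\le M$, such that the following hold.
\begin{enumerate}
\item Each ball of radius $s$ contains $\rho(g')y_j$ for at most $Me^{hs}$ pairs
$(g',j)$.
\item There are a factorization $g=g_1\cdots g_N$, with $g_i\in\mathcal D$ and
$N\le M\sqrt L$, and indices $j_0,\dots,j_N$, such that
\[
\sum_{i=1}^N d\big(y_{j_{i-1}},\rho(g_i)y_{j_i}\big)\le T.
\]
\end{enumerate}

\begin{lemma}\label{cheap}
There are at most $\exp(hT+C\sqrt L\log L)$ elements which are $T$--cheap. Here $C$
depends also on $M$.
\end{lemma}

\begin{proof}
We attach a \emph{table} to $(\rho,y_1,\dots,y_b)$. For each triple $(j,g,j')$ with
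$g\in\mathcal D$, the table records the integer $\lceil d(y_j,\rho(g)y_{j'})\rceil$ if
this is at most $2ML$, and records $\infty$ otherwise.

Choose isometries $m_j$ with $m_jo=y_j$. The table is determined by comparing each
number $q(m_j^{-1}\rho(g)m_{j'})$ with at most $2ML+1$ fixed numbers. Take as
variables the entries of the $m_j$, of the images of the generators, and of the
inverses of all these matrices. Then the table is determined by the signs of at most
$e^{C\sqrt L}$ polynomials of degree at most $CL$ in at most $C$ variables. By
Warren's theorem \cite{Wa,PR}, a list of $m$ real polynomials of degree at most $d$ in
$n$ variables takes at most $c_n(dm)^n$ sign patterns in $\{-,0,+\}^m$, where $c_n$
depends only on $n$. So at most $e^{C\sqrt L}$ tables occur.

Fix a table which comes from data satisfying condition 1. It has at most $Ce^{hs}$
triples with entry $s$. In a factorization as in condition 2, the entries
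$s_1,\dots,s_N$ of the triples $(j_{i-1},g_i,j_i)$ have sum at most $T+N\le2ML$. There
are at most $(CL)^N$ such sequences of entries, and each one accounts for at most
$C^Ne^{h(T+N)}$ factorizations. Now sum over $N\le M\sqrt L$ and over the tables.
\end{proof}

\section{Pleated surfaces}

In this section and the next, $G=\pi_1(\Sigma)$ and $\rho$ is admissible. We call the
given metric on $\Sigma$ the \emph{reference metric}. We call a conjugacy class
\emph{non-simple} if it is not a power of a simple closed curve. In particular it is
neither trivial nor peripheral.

\subsection{A long simple curve}

\begin{lemma}\label{long}
Suppose that $\Sigma$ is closed. There is a finite set of simple closed curves such
that each admissible $\rho$ gives one of them translation length at least $1$.
\end{lemma}

\begin{proof}
Let $a,b$ be standard generators for a one-holed torus in $\Sigma$. The curves $a$ and
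$a^kb$ are simple. If the lemma fails then for each $i\ge1$ there is an admissible
$\rho_i$ which gives length less than $1$ to $a$ and to all $a^kb$ with $|k|\le i$.

If all products of at most two members of a finite symmetric set of isometries of $X$
have translation length at most $2$, then some point is moved at most $\kappa$ by the
whole set \cite[Theorem 1.4]{BF}. We apply this to $\{a^{\pm1},b^{\pm1}\}$. After
conjugating and passing to a subsequence, the restrictions of the $\rho_i$ to
$\langle a,b\rangle$ converge to some $\rho$. The bound in Lemma \ref{growth} passes
to the limit, so $\rho$ is discrete and faithful. Also $\ell_\rho(a^kb)\le1$ for all
$k$.

As $k\to\infty$, the points $\rho(a^kb)o$ converge to a fixed point of $\rho(a)$ and
the points $\rho(a^kb)^{-1}o$ converge to a fixed point of $\rho(b^{-1}ab)$. These two
ideal points are distinct. Hence $\ell_\rho(a^kb)\to\infty$, a contradiction.
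\end{proof}

When $\Sigma$ is closed we may treat these finitely many curves one at a time. So from
now on we fix an oriented simple closed geodesic $a$, and we consider only
representations with $\ell_\rho(a)\ge1$.

\subsection{The construction}

We fix a geodesic lamination $\lambda$ on $\Sigma$. If $\Sigma$ has cusps, $\lambda$
is an ideal triangulation. If $\Sigma$ is closed, $\lambda$ consists of $a$ and an
ideal triangulation of $\Sigma-a$ whose edges spiral onto $a$, from both sides, in the
direction of its orientation.

The lift $\widetilde\lambda$ cuts the universal cover into ideal triangles. Their
vertices are the parabolic fixed points in the first case, and the attracting fixed
points of the conjugates of $a$ in the second. The \emph{fan} of a vertex $v$ is the
closure of the union of the triangles having $v$ as a vertex. Fans are convex. Their
interiors cover the plane; along the lifts of $a$ this is due to our choice of
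spiralling.

The following is Thurston's construction \cite{Th}, with comparison triangles in place
of totally geodesic ones.

\begin{lemma}\label{pleated}
There are a complete finite area hyperbolic metric $\sigma$ on $\Sigma$, in which we
take $\lambda$ to be geodesic, and a $\rho$--equivariant $1$--Lipschitz map
$f\colon\widetilde\Sigma_\sigma\to X$ with these properties.
\begin{enumerate}
\item $f$ maps each leaf of $\widetilde\lambda$ isometrically onto a geodesic.
\item For each vertex $v$ there are a Busemann function $\beta_v$ centered at $v$ and
a Busemann function $\beta'_v$ on $X$ such that $|\beta_v'\circ f-\beta_v|\le2$ on the
fan of $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Send each vertex $v$ to the corresponding parabolic or attracting fixed point
$\xi(v)\in\partial X$. Distinct vertices have non-commuting stabilizers, so $\xi$ is
injective. Thus each triangle of $\widetilde\lambda$ determines three geodesics in $X$
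which form an ideal triangle. There is a unique triple of pairwise tangent horospheres
centered at its vertices, and the points of tangency mark a point on each side.

Map the sides of an ideal triangle of $\HH^2$ isometrically to these three geodesics,
matching the marked points. This map is a limit of comparison maps for finite
triangles, so it is $1$--Lipschitz. Any $1$--Lipschitz map from a subset of $\HH^2$ to
a complete CAT$(-1)$ space has a $1$--Lipschitz extension to $\HH^2$ \cite{LS}. We use
this to fill in the triangles, equivariantly. Then we glue adjacent triangles by the
isometries which make their maps to $X$ agree.

Consider the bi-infinite chain of triangles around a vertex $v$, on one side of the
lift of $a$ if $\Sigma$ is closed. By the choice of the marked points, we can
normalize so that $\beta'_v\circ f=\beta_v$ on all the edges of the chain which end at
$v$. Here $\beta'_v$ is centered at $\xi(v)$. So the stabilizer of $v$ shifts
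$\beta_v$ by the same amount as its image shifts $\beta'_v$. At a cusp this amount is
$0$, and the metric is complete there.

When $\Sigma$ is closed the amount is $\ell_\rho(a)$. Hence the completion of
$\Sigma-a$ has two boundary geodesics of length $\ell_\rho(a)$, onto which the edges
spiral in the prescribed direction. The images of the spiralling edges converge to the
axis of $\rho(a)$, so $f$ extends to map the corresponding boundary lines
isometrically onto this axis. We glue the two boundary geodesics so that the maps
agree. This defines $\sigma$ and $f$.

In both cases $\beta'_v\circ f=\beta_v$ on every leaf ending at $v$. Each point of the
fan is within $1$ of such a leaf. This gives property 2.
\end{proof}

Let $w$ be non-simple. Let $w_\sigma$ be its geodesic representative for $\sigma$, and
let $\ell_\sigma(w)$ be the length of $w_\sigma$. The \emph{displacement} of an arc of
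$w_\sigma$ is $d(f(p),f(p'))$, where $p$ and $p'$ are the ends of a lift of the arc.

\begin{lemma}\label{pieces}
The geodesic $w_\sigma$ can be cut into $m\le C|w|$ \emph{pieces} with these
properties.
\begin{enumerate}
\item The displacement of any subarc of a piece is at least its length minus $5$.
\item If $\Sigma$ has cusps, a lift of a piece meets at most two leaves of
$\widetilde\lambda$. If $\Sigma$ is closed, all the leaves which it meets have a
common endpoint.
\end{enumerate}
\end{lemma}

\begin{proof}
The ordered set of triangles crossed by the axis of $w$ does not depend on the
hyperbolic metric. If $\Sigma$ has cusps, $w$ crosses $\lambda$ at most $C|w|$ times,
and we cut $w_\sigma$ at the crossings.

If $\Sigma$ is closed then, in the reference metric, the interiors of the fans form a
cover with a positive Lebesgue number. So we can select at most $C|w|$ triangles in
each period of the axis, in order, such that consecutive ones lie in a common fan. We
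cut $w_\sigma$ at an interior point of each selected triangle. By convexity each
resulting arc lifts into the interior of a fan, and so meets only leaves which end at
the vertex of that fan.

In both cases we have property 2, and each arc lifts into the fan of some $v$. Along
the axis, $\beta_v$ has the form $\log\cosh(t-t_0)$ plus a constant. We cut the arc
once more at $t_0$, if it contains $t_0$. On either side of $t_0$, the change in
$\beta_v$ between times $t$ and $t'$ is at least $|t-t'|-\log2$. Property 1 now
follows from Lemma \ref{pleated}, since $\beta'_v$ is $1$--Lipschitz.
\end{proof}

\subsection{Thick points give cut times}

Fix a small universal constant $\mu_0\in(0,1)$. A point of $\widetilde\Sigma_\sigma$
is \emph{thin} if some nontrivial element of $G$ moves it less than $\mu_0$, and
\emph{thick} otherwise. We use the same words in $\Sigma_\sigma$. We need the
following standard facts; see \cite{Bu}.
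\begin{itemize}
\item The thin components of $\widetilde\Sigma_\sigma$ are convex and at least $1$
apart. Their stabilizers are distinct maximal cyclic subgroups. Their quotients are
cusps and collars, with boundary circles of length at most $C$.
\item A thin point at distance $\delta$ from the thick part is moved at most
$Ce^{-\delta}$ by a generator of the stabilizer of its component. We call $\delta$ its
\emph{depth}.
\item The thick part of $\Sigma_\sigma$ has at most $C$ components. Each has intrinsic
diameter at most $C$ and carries a non-abelian subgroup of $G$. Hence each thick point
is moved at most $C$ by two non-commuting elements.
\end{itemize}
Choose points $p_1,\dots,p_b\in\widetilde\Sigma_\sigma$, one above each thick
component of $\Sigma_\sigma$. By Lemma \ref{growth},
\begin{equation}\label{basegrowth}
\text{a ball of radius $s$ in $X$ contains $\rho(g)f(p_j)$ for at most $Ce^{hs}$
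pairs $(g,j)$.}
\end{equation}

\begin{lemma}\label{thick}
Let $\alpha$ be a unit speed geodesic in $\widetilde\Sigma_\sigma$. If $\alpha(t)$ is
thick then $t$ is a cut time for $f\circ\alpha$, with constants $(C,\kappa)$.
\end{lemma}

\begin{proof}
Let $p=\alpha(s)$ and $p'=\alpha(u)$, where $s\le t\le u$ and $d(f(p),f(p'))\le R$. We
first bound the depths of $p$ and $p'$.

Suppose that $p$ has depth $\delta$ in a thin component with stabilizer
$\langle c\rangle$. By convexity $p'$ is not in this component. Whether $p'$ is thick
or thin, it is moved at most $C$ by some $g$ which does not commute with $c$. So $c$
and $g$ both move $f(p)$ by at most $2R+C$. On the other hand, at least $e^\delta/C$
powers of $c$ move $f(p)$ by at most $1$. Lemma \ref{growth} gives
$\delta\le\kappa R+C$. The same bound holds for $p'$.

Thus $p$ and $p'$ are within $\kappa R+C$ of translates of base points. Consequently
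$u-s=d(p,p')$ is within $\kappa R+C$ of $d(p_j,gp_{j'})$, for some triple $(j,g,j')$
with
\[
d\big(f(p_j),\rho(g)f(p_{j'})\big)\le\kappa R+C.
\]
By \eqref{basegrowth} there are at most $Ce^{\kappa R}$ such triples. So the set
\eqref{cut} can be covered by $Ce^{\kappa R}$ unit intervals.
\end{proof}

Let $\theta\in(0,1/3]$ be the resulting exponent in the Backtracking Lemma. It depends
only on $X$. If we cut $w_\sigma$ at thick points into $N$ arcs, with displacements
$d_1,\dots,d_N$, then Corollary \ref{periodic} gives
\begin{equation}\label{key}
\sum_{i=1}^N d_i\ \le\ \ell_\rho(w)+CN^\theta\ell_\sigma(w)^{1-\theta}.
\end{equation}

\subsection{Efficiency}

In each thin component of $\Sigma_\sigma$ we choose a \emph{crosscut}. In a cusp, this
is a ray of a leaf of $\lambda$ running from the boundary circle to infinity. In a
collar, it is an arc of a leaf which joins the two boundary circles. Such an arc
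exists because the core of the collar is shorter than $1$, hence is not $a$, and so is
crossed by a leaf.

Let $w$ be non-simple, so that $w_\sigma$ has thick points. A \emph{thin arc} is the
closure of a maximal thin subarc of $w_\sigma$. Its ends are thick. There are at most
$\ell_\sigma(w)$ thin arcs. The \emph{twisting} $k(\tau)$ of a thin arc $\tau$ is the
number of times it meets the crosscut.

\begin{lemma}\label{twist}
The displacement of a thin arc $\tau$ is at least its length minus $C(k(\tau)+1)$. The
total twisting of any $n$ thin arcs is at most $2(m+n)$, where $m$ is the number of
pieces in Lemma \ref{pieces}.
\end{lemma}

\begin{proof}
Lift $\tau$ to a thin component with stabilizer $\langle c\rangle$. The lifts of the
crosscut in this component are disjoint, and they cut its boundary into arcs of length
at most $C$. If the ends of $\tau$ are on the same boundary curve then the length of
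$\tau$ is at most $C(k(\tau)+1)$, and there is nothing to prove. Otherwise the ends of
$\tau$ are within $C(k(\tau)+1)$ of the two ends of one lift of the crosscut. The
first statement follows, because $f$ is isometric on that lift.

The lifts of the crosscut lie on the leaves $c^j\gamma$, $j\in\Z$, for one leaf
$\gamma$. In a collar, $\gamma$ crosses the axis of $c$, so a given ideal point is an
endpoint of at most two of these leaves. By Lemma \ref{pieces}, a lifted piece
therefore meets at most two of the leaves $c^j\gamma$, whether $\Sigma$ is closed or
cusped. The ends of the pieces divide $n$ thin arcs into at most $m+n$ parts. This
gives the second statement.
\end{proof}

\begin{lemma}\label{efficiency}
For every non-simple $w$ we have $\ell_\sigma(w)\le2\ell_\rho(w)+C|w|$.
\end{lemma}

\begin{proof}
Start with the ends of the $m$ pieces. Keep those which are thick, and replace each
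thin one by the two ends of the thin arc containing it. This cuts $w_\sigma$ at thick
points into $N\le2m\le C|w|$ arcs. Each is a thin arc or is contained in a piece. By
Lemmas \ref{pieces} and \ref{twist}, their total displacement is at least
$\ell_\sigma(w)-C|w|$. So \eqref{key} gives
\[
\ell_\sigma(w)\le\ell_\rho(w)+C|w|+C|w|^\theta\ell_\sigma(w)^{1-\theta}.
\]
By Young's inequality the last term is at most $\frac12\ell_\sigma(w)+C|w|$.
\end{proof}

\section{Theorem \ref{count}}

\subsection{Mapping class group orbits}

The metric $\sigma$ can be far from the reference metric, so we will count curves only
after applying a homeomorphism. The next lemma says that little is lost by doing this.
We need the bound to be uniform over all orbits.

\begin{lemma}\label{orbit}
For $L\ge2$, an orbit of the homeomorphism group of $\Sigma$ contains at most $L^C$
conjugacy classes of word length at most $L$.
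\end{lemma}

\begin{proof}
We replace any cusps by geodesic boundary components. Word length is then comparable
to hyperbolic length, and we work with the latter. For fixed $n$, the number of closed
geodesics with at most $n$ self-intersections and length at most $L$ is bounded by a
polynomial in $L$ \cite{BS}. So it suffices to consider the orbit of a primitive
non-simple geodesic $w$ of length at most $L$.

Let $Y$ be the subsurface filled by $w$, that is, a regular neighborhood of $w$
together with its complementary disks. Regard $w$ as a graph in $Y$. Repeatedly delete
an edge which separates a complementary disk from a different region, or which has a
free end. We are left with a graph $Z$ which carries $\pi_1(Y)$, has no free ends, and
has at most one complementary disk. There are finitely many possibilities for $(Y,Z)$
up to homeomorphism. For each one, fix a primitive loop $\eta$ in $Z$ whose homotopy
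class fills $Y$. Then $\eta$ has self-intersection number at most $C$ and length at
most $CL$. Its intersection number with $w$ is therefore at most $CL^2$.

Let $\psi$ be a homeomorphism such that the geodesic $\psi(w)$ has length at most $L$.
This geodesic cuts the geodesic $\psi(\eta)$ into at most $CL^2$ arcs, unless the two
coincide. Each arc lies in a complementary disk or annulus of $\psi(w)$ in the
subsurface which $\psi(w)$ fills. An arc in an annulus winds around it at most $C$
times, by the bound on self-intersections. Hence each arc is homotopic, relative to
its ends, to a path in $\psi(w)$ of length at most $CL$. So $\psi(\eta)$ has length at
most $CL^3$, and there are at most $L^C$ possibilities for it.

Finally, the homeomorphisms which preserve the class of $\eta$ preserve $Y$ up to
isotopy, and they act on the curves in $Y$ through a finite group of order at most
$C$. So $\psi(\eta)$ determines $\psi(w)$ up to $C$ choices.
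\end{proof}

\subsection{Putting it together}

There are at most $e^{CL}$ classes of word length at most $L$, so we may assume that
$T\le CL$. We may also assume that $L\ge2$. The powers of simple curves contribute at
most $L^C$ classes. So let $w$ be non-simple, with $|w|\le L$ and $\ell_\rho(w)\le T$.
Construct $\sigma$ and $f$ for this $\rho$. Lemma \ref{efficiency} gives
\[
\ell_\sigma(w)\le CL.
\]

\paragraph{Cutting the curve.}
Define the \emph{cost} of an arc of $w_\sigma$ with thick ends to be the length of its
thick part, plus the sum of $k(\tau)+1$ over the thin arcs $\tau$ which it contains.
By Lemma \ref{twist} the total cost of $w_\sigma$ is at most $CL$. Cut at the ends of
each thin arc of cost more than $\sqrt L$, and subdivide what remains. We get
$N\le C\sqrt L$ arcs with thick ends, each of which either is a thin arc or has cost
at most $2\sqrt L$. By \eqref{key} their displacements satisfy
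\begin{equation}\label{slow}
\sum_{i=1}^N d_i\le T+CL^{1-\theta/2}.
\end{equation}

\paragraph{Changing the marking.}
By Bers' theorem, the cores of the collars of $\Sigma_\sigma$ extend to a pants
decomposition with curves of length at most $C$; see \cite{Bu}. The thick part of each
pair of pants is $C$--bi-Lipschitz to a fixed compact pair of pants. There are
finitely many pants decompositions up to homeomorphism, and the twist parameters can
be made bounded by Dehn twists. So there is a homeomorphism $\psi$ from
$\Sigma_\sigma$ to the reference surface which maps the thick part into a fixed
compact set and stretches thick paths by a factor of at most $C$. After composing with
Dehn twists supported in the collars, we can also arrange that the image of the
crosscut of each collar is homotopic, relative to its ends, to a path of length at
most $C$.

Let $\widetilde\psi$ be a lift of $\psi$, and let $\psi_*$ be the automorphism of $G$
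such that $\widetilde\psi(gp)=\psi_*(g)\widetilde\psi(p)$. We choose the base points
$p_j$ within their orbits so that the points $\widetilde\psi(p_j)$ lie in a fixed
compact set.

\paragraph{Counting.}
Lift our $N$ arcs to consecutive segments $[z_{i-1},z_i]$ of the axis of $w$, so that
$z_N=wz_0$. Join each $z_i$ to a point $\gamma_ip_{j_i}$, with $\gamma_i\in G$, by a
thick path of length at most $C$. We take $\gamma_N=w\gamma_0$ and $j_N=j_0$. Put
\[
g_i=\psi_*(\gamma_{i-1}^{-1}\gamma_i),\qquad \rho'=\rho\circ\psi_*^{-1},\qquad
y_j=f(p_j).
\]
Then $g_1\cdots g_N$ is conjugate to $\psi_*(w)$, and
$d(y_{j_{i-1}},\rho'(g_i)y_{j_i})\le d_i+C$.

Relative to its ends, a thin arc $\tau$ is homotopic to a path which winds at most
$k(\tau)+C$ times around a boundary circle and then, if $\tau$ changes sides, follows
the crosscut and a bounded arc of the other boundary circle. So if the $i$th arc is a
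thin arc then $g_i=uc^kv$, with $|u|,|c|,|v|\le C$ and $|k|\le CL$. For the same
reason, if the $i$th arc has cost at most $2\sqrt L$ then $|g_i|\le C\sqrt L$.

By \eqref{basegrowth} and \eqref{slow}, the element $g_1\cdots g_N$ is
$(T+CL^{1-\theta/2})$--cheap, for a constant $M$ which does not depend on $\rho$, $w$,
$L$ or $T$. By Lemma \ref{cheap}, the class $\psi_*(w)$ lies in a fixed set of
cardinality at most
\[
\exp\big(hT+CL^{1-\theta/2}+C\sqrt L\log L\big).
\]
By Lemma \ref{orbit}, each member of this set comes from at most $L^C$ classes $w$.
This proves Theorem \ref{count}, with $\epsilon=\theta/2$. \qed

\section{The remaining results}

\subsection{Proof of Theorem \ref{quotients}}

Suppose that $\rho$ realizes $\Gamma$, and let $g\in G$ have infinite order. Then
$\rho(g)$ is parabolic if and only if it has just one fixed point in the limit set. On
$Q_\Gamma$, the element $g$ has just one fixed point if and only if $g$ is parabolic
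or its axis belongs to $\Gamma$. So $\rho$ takes parabolics to parabolics, and
$\Gamma$ consists exactly of the axes of the hyperbolic elements $g$ with
$\ell_\rho(g)=0$.

Let $G'$ be a torsion-free normal subgroup of finite index $k$ in $G$. The restriction
of $\rho$ to $G'$ is admissible, and a hyperbolic element $g$ is determined by
$g^k\in G'$. Let $\epsilon=\theta/2$ as above. By Theorem \ref{count}, at most
$\exp(Cn^{1-\epsilon})$ closed geodesics of word length $n$ occur in realized
patterns.

Now suppose that $\Gamma$ has size at most $L$. Call one of its closed geodesics
\emph{long} if its word length exceeds $\sqrt L$, and \emph{short} otherwise. There
are at most $\sqrt L$ long geodesics, so there are at most $(L+1)^{\sqrt L}$ choices
for the list of their word lengths $n_i$. For each list, H\"older's inequality bounds
the number of choices for the long geodesics by
\[
\prod_i\exp(Cn_i^{1-\epsilon})\le\exp(CL^{1-\epsilon/2}).
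\]

An isometry of $X$ has translation length $0$ if and only if all the eigenvalues of
its matrix have modulus $1$. This is a semialgebraic condition, so it is decided by
the signs of a fixed finite list of polynomials in the entries. Hence the set of short
geodesics of $\Gamma$ is determined by the signs of at most $e^{C\sqrt L}$
polynomials, of degree at most $C\sqrt L$, in the entries of the images of the
generators and their inverses. By Warren's theorem there are at most $e^{C\sqrt L}$
possibilities for this set. Multiplying our bounds proves the theorem, with exponent
$\epsilon/2$. \qed

\subsection{Proof of Theorem \ref{continuity}}

Let $\rho\in\DF(G,X)$ be $D$--bounded. Give the edges of the Cayley graph length $D$.
The orbit map $g\mapsto\rho(g)o$ extends to a $1$--Lipschitz map of the graph into
$X$. Let $x$ be its restriction to a geodesic. If $d(x(s),x(u))\le R$ then $|u-s|$ is
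within $2D$ of $D|g|$, for some $g$ with $d(o,\rho(g)o)\le R+2D$. Some two generators
do not commute, so by Lemma \ref{growth} there are at most $Ce^{hR}$ such $g$. Thus
every time is a cut time with constants $(C,h)$.

For the rest of the paper let $\theta=1/(2h+1)$. The Backtracking Lemma says that if
$g=g_1\cdots g_N$ and $|g|=\sum|g_i|$, then
\begin{equation}\label{word}
\sum_{i=1}^N d(o,\rho(g_i)o)\ \le\ d(o,\rho(g)o)+CN^\theta|g|^{1-\theta}.
\end{equation}

For an integer $r\ge1$, form the Cayley graph of $G$ with respect to all nontrivial
elements of word length at most $r$, and give each edge labelled $g$ the length
$d(o,\rho(g)o)+1$. Let $\ell_{\rho,r}$ be the stable translation length for the action
of $G$ on this graph. Let $\|w\|=\lim|w^k|/k$. Cut a shortest word for $w^k$ into
blocks of length $r$, apply \eqref{word}, divide by $k$, and let $k\to\infty$. This
gives the second of the inequalities
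\begin{equation}\label{approx}
\ell_\rho(w)\ \le\ \ell_{\rho,r}(w)\ \le\ \ell_\rho(w)+Cr^{-\theta}\|w\|.
\end{equation}
The first is the triangle inequality.

When a torsion-free hyperbolic group acts properly, cocompactly and isometrically on a
geodesic metric space, the stable length extends to a continuous homogeneous function
on currents \cite[Theorem 1.5]{EPS}. This applies to $\|\cdot\|$ and to each
$\ell_{\rho,r}$. For fixed $r$, the finitely many edge lengths are positive and depend
continuously on $\rho$. So $\ell_{\rho',r}/\ell_{\rho,r}\to1$ uniformly as
$\rho'\to\rho$. Hence $(\rho,\mu)\mapsto\ell_{\rho,r}(\mu)$ is continuous on
$\DF(G,X)\times\Curr(G)$.

By \eqref{approx} and density, for $r'\ge r$ and $D$--bounded $\rho$ we have
\[
|\ell_{\rho,r}(\mu)-\ell_{\rho,r'}(\mu)|\le Cr^{-\theta}\|\mu\|
\]
for every current $\mu$. Each representation has a neighborhood which is $D$--bounded
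for some $D$. So our functions converge locally uniformly as $r\to\infty$. The limit
is continuous and homogeneous, and by \eqref{approx} it extends $\ell_\rho$.
Uniqueness follows from density. \qed

\subsection{Proof of Corollary \ref{entropy}}

Let $\delta>0$. By Theorem \ref{continuity} there is a neighborhood $U$ of $\mu$, in
the space of invariant probability measures, on which
$\ell_\rho<\ell_\rho(\mu)+\delta$. By the large deviation lower bound for closed
orbits \cite{Ki}, for all large $L$ there are at least $e^{(\ent(\mu)-\delta)L}$
closed geodesics of length at most $L$ whose probability measures lie in $U$. Each of
them has word length at most $CL$ and translation length at most
$(\ell_\rho(\mu)+\delta)L$. Theorem \ref{count} gives
\[
\ent(\mu)-\delta\le h\,(\ell_\rho(\mu)+\delta),
\]
and we let $\delta\to0$. For the second statement, Theorem \ref{continuity} shows that
$\ell_\rho$ vanishes on any weak limit of the measures carried by the $w_k$. \qed

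\subsection{Proof of Theorem \ref{bounded}}

As before we may assume that $L\ge2$ and $T\le CL$. Let $w$ be a shortest element of
its conjugacy class, with $|w|\le L$ and $\ell_\rho(w)\le T$. After discarding
finitely many classes we may assume that $|w|$ exceeds any given constant. The path
spelled by the powers of a shortest word for $w$ is a $|w|$--local geodesic, hence a
uniform quasigeodesic. So a geodesic from $1$ to $w^k$ has vertices, in order, within
$C$ of $1,w,\dots,w^k$.

These vertices cut the geodesic into $k$ parts of length at most $L+C$. Cut each part
into at most $C\sqrt L$ blocks of length at most $\sqrt L$. By \eqref{word}, the sum
of $d(o,\rho(g)o)$ over all the blocks $g$ is at most
\[
d(o,\rho(w)^ko)+CkL^{1-\theta/2}.
\]
So, when $k$ is large, the sum over the blocks in some one part is at most
$T+CL^{1-\theta/2}$. The product of these blocks, with one extra factor of word length
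at most $C$ at each end, is $w$. Together with Lemma \ref{growth}, this shows that $w$
is $(T+CL^{1-\theta/2})$--cheap, with the single base point $o$. Lemma \ref{cheap}
completes the proof. \qed

\end{document}
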